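\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\BF}{\mathrm{BF}}
\newcommand{\floor}[1]{\left\lfloor #1\right\rfloor}

\begin{document}

\title{The Depth of Branch-and-Bound on Tseitin Formulas}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine how deep a branch-and-bound tree with general split disjunctions, also called a Stabbing Planes proof, must be to refute the Tseitin formulas. For graphs of bounded degree on $n$ vertices the known bounds were $O(\log^2 n)$ and $\Omega(\log n)$. We show that the upper bound is optimal on grids and on butterflies. We also show that tree-like cutting-plane refutations of these formulas need $n^{\Omega(\log n)}$ lines, whatever the size of their coefficients. The proof pulls the tree back along a random integral affine map and uses entropy to bound what linear queries reveal about parities. Finally, we show that binarizing a few sums of variables reduces the depth to $O(\log n)$.
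\end{abstract}

\section{Introduction}

A branch-and-bound tree proves that a polytope has no integer point by splitting it along disjunctions $\pi^Tx\le\pi_0$ or $\pi^Tx\ge\pi_0+1$ until every piece is empty. When arbitrary integral vectors $\pi$ are allowed, such trees form the Stabbing Planes proof system of Beame et al.\ \cite{BFI}. Lower bounds are known for several specially structured instances \cite{BFI,DDM,GP}, and \cite{BCDJ,FGI} compare these trees with cutting planes.

In this paper we study the standard test case for both methods. Given a connected graph $G=(V,E)$ on $n$ vertices and charges $c\in\{0,1\}^V$ with odd sum, the \emph{Tseitin formula} asks for $x\in\{0,1\}^E$ with
\begin{equation}\label{eq:ts}
\textstyle\sum_{e\in\delta(v)}x_e\equiv c_v \pmod 2\qquad\text{for all }v\in V .
\end{equation}
There is no solution, and these formulas were long expected to be hard for cutting planes \cite{CCT}. On expanders their Chv\'atal rank is linear \cite{BGH}. Nevertheless, for graphs of bounded degree, Beame et al.\ \cite{BFI} gave a branching tree of depth $O(\log^2n)$. It locates a violated vertex by $O(\log n)$ parity tests, each of which takes $O(\log n)$ branchings. Dadush and Tiwari \cite{DT} turned this construction into a cutting-plane refutation with $n^{O(\log n)}$ lines.

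Whether depth $\log^2n$ is necessary has remained open. The closest result is due to Dantchev, Galesi, Ghani and Martin \cite{DGGM}, who proved a lower bound of $\Omega(\log n)$, in particular for grids. The usual reduction to two-party communication \cite{IPU,BFI} cannot do better, since two players can find a violated vertex with $O(\log n)$ bits. For the same reason it says nothing about tree-like cutting planes. To our knowledge, no superlogarithmic bound on the depth of branching trees, and no superpolynomial bound on the size of tree-like cutting-plane refutations, was known for Tseitin formulas of bounded degree.

Our main result is that the depth is $\Theta(\log^2n)$ for square grids and for wrapped butterflies. The lower bound holds even for decision trees that use arbitrary real linear queries and may err. It implies that tree-like cutting-plane refutations have $n^{\Omega(\log n)}$ lines, which is tight if semantic inferences are allowed. We do not bound the size of branching trees of unrestricted depth, or of cutting-plane proofs that reuse lines.

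We transfer bounds to grids and between formulations by the principle that Dash, G\"unl\"uk and Hildebrand \cite{DGH} use to compare binary extended formulations: an integral affine map pulls splits back to splits. They apply it to maps defined on a simplex. Our main proof uses a random integral affine map defined on a cube, whose coordinates flip edge-disjoint cycles and paths. Flipping a cycle keeps the violated vertices, and flipping a path creates two new ones. However, \emph{twice} the effect of a path on a linear form is a short sum of effects of cycles. We deduce that, at a suitable scale, a tree of depth $D$ gains only $O(D/\log n)$ bits about the paths, whereas a correct tree needs $\Omega(\log n)$ bits.

Several ingredients come from elsewhere. Paths are used to move and hide violated vertices in \cite{BPS,GoP}, and the final comparison of two input distributions follows the pattern of Razborov's corruption bound \cite{Raz}. The entropy inequalities for sums are of the kind developed in \cite{KV,Tao,KM}. Entropy increments of a random walk are used to control the effect of a shift in \cite{BDKY}.

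Section~\ref{sec:prelim} defines the proof systems and reduces them to decision trees. Section~\ref{sec:cubes} develops the basic properties of the random cubes, and Section~\ref{sec:main} proves the lower bounds. In Section~\ref{sec:bin} we show that a binary extended formulation admits much shallower trees.

\section{Preliminaries}\label{sec:prelim}

We first fix the proof systems and then record two reductions.

\subsection{Notation}

Logarithms are binary. We write $H$, $h$ and $I$ for entropy, differential entropy and mutual information. For $U\subseteq V$, let $\delta(U)$ be the set of edges with exactly one end in $U$. A vector $x\in\{0,1\}^E$ \emph{violates} $v$ if \eqref{eq:ts} fails at $v$. Every $x$ violates an odd number of vertices. The \emph{Tseitin polytope} $P(G,c)$ consists of all $x\in[0,1]^E$ that satisfy the clause inequalities
\[
\sum_{e\in S}(1-x_e)+\sum_{e\in\delta(v)\setminus S}x_e\ge1\qquad\text{for }v\in V,\ S\subseteq\delta(v),\ |S|\not\equiv c_v\pmod 2 .
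\]

A \emph{branching tree} for a polytope $P$ is a rooted binary tree. The two edges below an inner node are labeled $\pi^Tx\le\pi_0$ and $\pi^Tx\ge\pi_0+1$, with $\pi$ and $\pi_0$ integral. For each leaf, no point of $P$ satisfies all labels on the path to that leaf.

A \emph{tree-like semantic refutation} of $P(G,c)$ is a binary tree of linear inequalities, called lines. Its leaves are defining inequalities of $P(G,c)$, and its root is $0\ge1$. Every other line, and the root, holds for all 0-1 vectors that satisfy its children. Tree-like Gomory--Chv\'atal proofs are a special case.

A \emph{linear decision tree} asks queries ``$a^Tx>b$?'', with $a\in\R^E$ and $b\in\R$, about an input $x\in\{0,1\}^E$, and outputs a vertex at each leaf. It is \emph{correct} on $x$ if $x$ violates the output.

\subsection{Integral affine maps and decision trees}

A map $f(x)=Mx+t$ is \emph{integral affine} if $M$ and $t$ are integral. The next observation is the form that the transformation theorem of \cite{DGH} takes for trees.

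\begin{proposition}\label{prop:pull}
Let $f$ be integral affine with $f(P)\subseteq Q$. Every branching tree for $Q$ yields a branching tree for $P$ of the same shape. Likewise, a linear decision tree applied to $f(x)$ is a linear decision tree in $x$.
\end{proposition}
\begin{proof}
Replace $(\pi,\pi_0)$ by $(M^T\pi,\pi_0-\pi^Tt)$. A point of $P$ that survives to a leaf would be mapped to a point of $Q$ that does. The same substitution applies to queries.
\end{proof}

The second reduction is standard; part (b) is from \cite{IPU}.

\begin{proposition}\label{prop:ldt}
There is a linear decision tree that is correct on all inputs and has
\begin{itemize}
\item[(a)] depth $D+\lceil\log n\rceil$, if $P(G,c)$ has a branching tree of depth $D$;
\item[(b)] depth $O(\log S)$, if $P(G,c)$ has a tree-like semantic refutation with $S$ lines.
\end{itemize}
\end{proposition}
\begin{proof}
(a) Follow $x$ to a leaf. By Farkas' lemma, a nonnegative combination of the slacks of the constraints at this leaf is identically $-1$. The bounds and the branching constraints have nonnegative slack at $x$. Hence $\sum_vg_v(x)<0$, where the affine function $g_v$ collects the terms of the clauses at $v$. One query finds a half of the vertices over which the sum is still negative. After $\lceil\log n\rceil$ queries we have a vertex with $g_v(x)<0$, and $x$ violates it.

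(b) Choose a subtree that contains a constant fraction of the lines and misses a constant fraction, and ask whether $x$ violates its root. If so, continue in the subtree, and otherwise delete it. The search ends at a violated leaf, which must be a clause.
\end{proof}

\section{Basic properties of random cubes}\label{sec:cubes}

In this section we describe the hard graph and the cubes that we map into its assignments. Throughout, $L$ is larger than an absolute constant, and
\[
w=2^{\floor{L/100}},\qquad \varepsilon=2^{-L/10}.
\]

\subsection{The butterfly and its frames}

The \emph{wrapped butterfly} $\BF_L$ has vertices $(i,b)$ with $i\in\Z_L$ and $b\in\{0,1\}^{\Z_L}$. It has an edge of \emph{level} $i$ between $(i,b)$ and $(i+1,b')$ whenever $b$ and $b'$ agree outside position $i$. The graph is connected and 4-regular. The four edges of level $i$ with the same bits outside position $i$ form a cycle, which we call a \emph{square}. The squares partition the edge set.

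The \emph{route} from $(0,b)$ to $(0,b')$ rewrites $b$ into $b'$ one position at a time, so it has one edge on each level. In a \emph{random route}, $b$ and $b'$ are uniform and independent. Its edge on level $i$ is then uniform among the edges of that level.

Fix any charges with odd sum. The input distribution $\mu$ chooses a uniform vertex $v$ of the form $(0,b)$, and then a uniform $x$ among the vectors that violate only $v$. We write $v=v(x)$. Flipping the four bits on a square preserves both $\mu$ and $v(x)$.

A \emph{frame} of size $\tau$ is a list of $w$ random routes and $\tau$ uniformly random squares, all independent. For $\alpha\in\{0,1\}^w$ and $\beta\in\{0,1\}^\tau$, let $x^{\alpha,\beta}$ arise from $x$ by flipping, one after another, the routes selected by $\alpha$ and the squares selected by $\beta$. From now on $x$ has law $\mu$, the vectors $\alpha$ and $\beta$ are uniform, and $x,\alpha,\beta$ and the frame are independent.

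To \emph{sign the frame by $x$} is to replace each member by the vector in $\R^E$ that equals $1-2x_e$ on its edges $e$ and is zero elsewhere. Call these vectors $p_1,\dots,p_w$ and $q_1,\dots,q_\tau$. If the members are edge-disjoint, then
\begin{equation}\label{eq:cube}
x^{\alpha,\beta}=x+\sum_{i=1}^w\alpha_ip_i+\sum_{k=1}^\tau\beta_kq_k ,
\end{equation}
which is an integral affine map on a cube. In an \emph{ideal} signed frame, all signs of all members are instead independent and uniform.

We next show that a short description of $x$ reveals almost nothing about the signs.

\begin{lemma}\label{lem:hidden}
Let $\tau\le w^4$, and let $\Gamma$ be a function with $H(\Gamma(x))\le L^3$. The frame is edge-disjoint with probability at least $1-\varepsilon$. Moreover, the joint law of $\Gamma(x)$ and the frame signed by $x$ is within total variation distance $\varepsilon$ of the law of $\Gamma(x)$ and an independent ideal signed frame.
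\end{lemma}
\begin{proof}
We first show that the four vertices of a square on level $i$ are connected by other squares nearby. Fix the bits outside positions $i-1,i,i+1$. This leaves four lower, four middle and four upper squares, on levels $i-1$, $i$ and $i+1$, with 32 vertices in all. Index the middle squares by $(b_{i-1},b_{i+1})$. The middle square $(s,t)$ meets both lower squares with $b_{i+1}=t$ and both upper squares with $b_{i-1}=s$, and these cover its vertices. They are linked by the chain of middle squares $(1-s,t)$, $(1-s,1-t)$, $(s,1-t)$, in which consecutive members meet a common upper or lower square.

Now draw $K=2^{\floor{L/4}}$ independent frames. Call the draw \emph{good} if any two of their members are at distance more than 32. Two independent members are within distance 32 with probability $O(L2^{-L})$. There are at most $2Kw^4$ members, so the draw is bad with probability $O(L2^{-0.42L})$. This proves the first claim.

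Fix a good draw, and let $T$ be the set of its edges. The ends of every edge of $T$ are connected outside $T$. For a square this was shown above, and for an edge of a route we use the other three edges of its square. So $\BF_L-T$ is connected. Every assignment to $T$ therefore has the same number of extensions that violate exactly a given vertex, and $x$ is uniform on $T$.

In particular, the restrictions $x^{(1)},\dots,x^{(K)}$ of $x$ to the $K$ frames are independent and uniform. Thus
\[
\sum_{j=1}^K I(\Gamma(x);x^{(j)})\le H(\Gamma(x))\le L^3 .
\]
By Pinsker's inequality, the distance between the law of $(\Gamma(x),x^{(j)})$ and the product of its marginals is at most $\sqrt{L^3/K}$ on average over $j$. Averaging over the draw, the distance in the lemma is at most $\sqrt{L^3/K}+O(L2^{-0.42L})\le\varepsilon$.
\end{proof}

Once routes have been flipped, the original violated vertex cannot be recognized.

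\begin{lemma}\label{lem:sym}
Every function $o:\{0,1\}^E\to V$ satisfies $\Pr[o(x^{\alpha,\beta})=v(x)]\le 3/w$.
\end{lemma}
\begin{proof}
Condition on $\alpha$, and let $k$ be the number of its ones. The vertex $v(x)$ and the ends of the selected routes form a list of $2k+1$ independent uniform vertices of the form $(0,b)$. Given the list, $x^{\alpha,\beta}$ is uniform among the vectors that violate exactly the vertices of odd multiplicity. This law does not depend on the order of the list. So if the entries are distinct, the output is the first entry with probability at most $1/(2k+1)$. The total probability is at most $(2w+1)^22^{-L}+\E\frac1{k+1}\le(2w+1)^22^{-L}+\frac2{w+1}\le\frac3w$.
\end{proof}

\subsection{Entropy of noisy linear measurements}

Let $A$ be a real matrix with $m$ rows and with columns indexed by $E$. Let $N$ be uniform on $[0,1)^m$ and independent of everything else. For a random vector $Z\in\R^E$ with finitely many values, put
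\[
F_A(Z)=h(AZ+N)=I(Z;AZ+N).
\]
The two expressions agree because $h(N)=0$. In particular $0\le F_A(Z)\le H(Z)$. For a matrix without rows, $F_A=0$. We write $(A,a)$ for $A$ with the row $a^T$ appended.

\begin{lemma}\label{lem:F}
Let $Z,Z',Z''$ be independent, and let $A'$ arise from $A$ by multiplying each row by a power $2^j$ with $j\ge0$, which may depend on the row. Then
\begin{itemize}
\item[(a)] $0\le F_A(Z+Z'+Z'')-F_A(Z+Z'')\le F_A(Z+Z')-F_A(Z)$;
\item[(b)] $F_A(Z)\le F_{A'}(Z)$;
\item[(c)] $0\le F_{(A',a)}(Z)-F_{A'}(Z)\le F_{(A,a)}(Z)-F_A(Z)$.
\end{itemize}
\end{lemma}
\begin{proof}
We have $F_A(Z+Z')-F_A(Z)=I(Z';A(Z+Z')+N)$, and adding $AZ''$ to the observation cannot increase this information. This gives (a).

For (b) and (c) it suffices to double one row. Add an independent fair bit to the corresponding coordinate of $A'Z+N$, and halve that coordinate. Jointly with $Z$, the result has the law of $AZ+N$. So (b) follows by data processing. The same argument gives (c), because $F_{(A,a)}(Z)-F_A(Z)=h(a^TZ+N'\mid AZ+N)\ge h(N')=0$, where $N'$ is the new noise coordinate.
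\end{proof}

For a fixed signed frame, consider the following random vectors, in which only $\alpha$ and $\beta$ are random:
\[
Z_0=\sum_{k=1}^\tau\beta_kq_k,\qquad Z_1=Z_0+\sum_{i=1}^w\alpha_ip_i .
\]
Averaging over an ideal signed frame of size $\tau$, define
\[
\Phi_A(\tau)=\E\,F_A(Z_0),\qquad \Psi_A(\tau)=\E\,F_A(Z_1).
\]
Then $0\le\Phi_A(\tau)\le\tau$. By Lemma~\ref{lem:F}(a), the increments $\Phi_A(\tau+1)-\Phi_A(\tau)$ are nonnegative and nonincreasing.

We will also need pointwise versions of these quantities. For a signed frame and a value of $N$, let
\[
\rho_0=\Pr_\beta\bigl[N+AZ_0\in[0,1)^m\bigr],\qquad
\rho_1=\Pr_{\alpha,\beta}\bigl[N+AZ_1\in[0,1)^m\bigr].
\]
Taking $\alpha=0$ and $\beta=0$ shows that $\rho_0\ge2^{-\tau}$ and $\rho_1>0$.

\begin{lemma}\label{lem:point}
For an ideal signed frame and a uniform $N$,
\[
\E\log(1/\rho_0)=\Phi_A(\tau),\qquad \E\log(1/\rho_1)=\Psi_A(\tau),\qquad \E(\rho_1/\rho_0)\le1 .
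\]
\end{lemma}
\begin{proof}
Fix the signed frame. Let $f$ be the density of $Y=AZ_1+N$, and let $f_\alpha$ be its density given $\alpha$. Then
\[
-\E\log f(Y)=F_A(Z_1),\qquad -\E\log f_\alpha(Y)=F_A(Z_0),\qquad \E\bigl[f(Y)/f_\alpha(Y)\bigr]\le1 .
\]
Let $Z_0'$ and $Z_1'$ be formed from a fresh pair $(\alpha',\beta')$. The values $f_\alpha(Y)$ and $f(Y)$ are the probabilities, over this pair, that $N+A(Z_0-Z_0')$ and $N+A(Z_1-Z_1')$ lie in $[0,1)^m$.

We have $(\beta_k-\beta_k')q_k=(\beta_k\oplus\beta_k')(2\beta_k-1)q_k$, and the same identity holds for routes. Negating members of an ideal signed frame preserves its law. Hence, once the frame is random, the pair $(f_\alpha(Y),f(Y))$ has the law of $(\rho_0,\rho_1)$.
\end{proof}

\subsection{Routes add little entropy}

The next lemma is the central step. It bounds the information about the routes by the growth of $\Phi_A$ over a single doubling of the scale.

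\begin{lemma}\label{lem:core}
For every matrix $A$ the following hold.
\begin{itemize}
\item[(a)] If $\Lambda$ is a positive integer and $\tau'\ge\Lambda^2\tau$, then $\Phi_{\Lambda A}(\tau)\le2\Phi_A(\tau')$.
\item[(b)] If $\tau\ge wL^2$, then $\Psi_A(\tau)-\Phi_A(\tau)\le9\bigl(\Phi_A(2\tau)-\Phi_A(\tau)\bigr)$.
\end{itemize}
\end{lemma}
\begin{proof}
Draw $\tau'$ further ideal signed squares. For fixed squares, let $X$ be the sum of a uniformly random subset of them. With an independent fair bit $\xi$, define
\[
d(g)=\bigl(F_A(X+\xi g)-F_A(X)\bigr)^{1/2}\qquad\text{for }g\in\R^E .
\]
Here $d(g)^2$ is the Jensen--Shannon divergence between the law of $AX+N$ and its translate by $Ag$. The square root of this divergence is a metric \cite{ES}. (The case of finite probability spaces suffices, as our densities are step functions.) The divergence is also invariant under translating both laws. Therefore
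\[
d(-g)=d(g),\qquad d(g+g')\le d(g)+d(g').
\]
For fixed vectors $g_j$ and independent fair bits $\xi_j$, repeated use of Lemma~\ref{lem:F}(a) gives
\begin{equation}\label{eq:absorb}
F_A\Bigl(\sum_j\xi_jg_j\Bigr)\le F_A\Bigl(X+\sum_j\xi_jg_j\Bigr)\le F_A(X)+\sum_jd(g_j)^2 .
\end{equation}
Let $\Delta=\Phi_A(\tau'+1)-\Phi_A(\tau')$. For an independent ideal signed square $q$ we have $\E\,d(q)^2=\Delta$, where the expectation includes the squares that define $X$.

(a) Apply \eqref{eq:absorb} to the vectors $\Lambda q_k$. This gives $\Phi_{\Lambda A}(\tau)\le\Phi_A(\tau')+\Lambda^2\tau\Delta$. Since the increments are nonincreasing, $\tau'\Delta\le\Phi_A(\tau')$.

(b) Take $\tau'=2\tau$ and put $\sigma=\Phi_A(2\tau)-\Phi_A(\tau)$, so that $\tau\Delta\le\sigma$. Let $e$ be a uniform edge, with unit vector $\chi_e$. Let $q$ be its square with uniform signs, and let $q'$ be $q$ with the sign at $e$ reversed. Both are ideal signed squares, and $q-q'=\pm2\chi_e$. Hence
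\[
\E\,d(2\chi_e)^2\le\E\bigl(d(q)+d(q')\bigr)^2\le4\Delta .
\]
A random route has one uniform edge on each level. By the triangle and Cauchy--Schwarz inequalities, $\E\,d(2p_i)^2\le4L^2\Delta$. Also $\E\,d(2q_k)^2\le4\Delta$.

By Lemma~\ref{lem:F}(b), $F_A(Z_1)\le F_{2A}(Z_1)=F_A(2Z_1)$. Applying \eqref{eq:absorb} to the vectors $2q_k$ and $2p_i$, we obtain
\[
\Psi_A(\tau)\le\Phi_A(2\tau)+4\tau\Delta+4wL^2\Delta\le\Phi_A(\tau)+\sigma+8\tau\Delta\le\Phi_A(\tau)+9\sigma .\qedhere
\]
\end{proof}

\section{The depth of branching trees}\label{sec:main}

We now apply these properties to the queries of a decision tree. Entropies and probabilities will be linked by randomly shifted grids, as follows.

Suppose that $A$ is a matrix with $m$ rows that may depend on $x$. Let $\theta$ be uniform on $[0,1)^m$ and independent of everything else. Take for $N$ the fractional part of $Ax+\theta$, which is uniform and independent of $x$ and the frame. If the frame is edge-disjoint and signed by $x$, then \eqref{eq:cube} gives
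\begin{equation}\label{eq:dither}
\rho_0=\Pr_\beta\bigl[\floor{Ax^{0,\beta}+\theta}=\floor{Ax+\theta}\bigr],\qquad
\rho_1=\Pr_{\alpha,\beta}\bigl[\floor{Ax^{\alpha,\beta}+\theta}=\floor{Ax+\theta}\bigr].
\end{equation}

\subsection{Choosing a resolution for each query}

The coefficients of the queries are unrestricted, so their exact values may carry too much information. We next choose resolutions that are fine enough to determine the answers and coarse enough to keep the entropy at $O(D)$.

\begin{lemma}\label{lem:res}
Consider a linear decision tree of depth $D$, where $1\le D\le L^2$. There are a function $\Gamma$ on $\{0,1\}^E$, a matrix $A_\gamma$ with $D$ rows for each value $\gamma$ of $\Gamma$, and an integer $\tau\in[w^2,w^3]$ with the following properties, where $A=A_{\Gamma(x)}$.
\begin{itemize}
\item[(i)] The value of $\Gamma$ determines the leaf, and $H(\Gamma(x))\le L^3$.
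\item[(ii)] With probability at least $9/10$, the input $x$ is \emph{interior}, meaning that every $x'\in\{0,1\}^E$ with $\|A(x'-x)\|_\infty<1$ has $\Gamma(x')=\Gamma(x)$.
\item[(iii)] $\E\bigl[\Phi_A(2\tau)-\Phi_A(\tau)\bigr]\le26D/\log w$.
\end{itemize}
\end{lemma}
\begin{proof}
We may assume that all leaves have depth $D$. By raising thresholds slightly, we may also assume that no 0-1 vector lies on a query hyperplane. For an input $x$, let $(a_i,b_i)$ be its $i$th query and let $m_i=|a_i^Tx-b_i|>0$.

Put $\Lambda=100D$. Call $x$ \emph{regular} if none of the intervals $[(1-1/\Lambda)m_i,(1+1/\Lambda)m_i]$ contains a power of two. If we multiply all queries by $2^u$ with $u$ uniform in $[0,1)$, a given interval contains a power of two with probability at most $3/\Lambda$. So we can rescale the queries so that $x$ is regular with probability at least $9/10$.

\smallskip
\emph{Definition of $\Gamma$.} Let $r_i=2^{\floor{\log m_i}}$, and let $\mathcal R$ be the finite set of all such numbers, over all inputs and all $i$. Write $t=w^4$. We define $j_i$, $r_i^-$ and $r_i^+$ for $i=1,\dots,D$ in turn. Let $A^-_{i-1}$ have the rows $a_l^T/r_l^-$ for $l<i$, and let
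\[
\varphi_i(r)=\Phi_{(A^-_{i-1},\,a_i/r)}(t)-\Phi_{A^-_{i-1}}(t)\in[0,t].
\]
Set $j_i=\floor{\varphi_i(r_i)}$. Let $r_i^-$ and $r_i^+$ be the least and the greatest $r\in\mathcal R$ with $\floor{\varphi_i(r)}=j_i$. Thus
\[
r_i^-\le r_i\le m_i<2r_i\le2r_i^+ .
\]
Let $\Gamma(x)$ consist of the leaf of $x$ and the numbers $j_1,\dots,j_D$. It determines all $r_i^\pm$, and hence the matrices $A^\pm$ with rows $a_i^T/r_i^\pm$. We take $A=\Lambda A^-$.

Since $H(\Gamma(x))\le D(1+\log(t+1))\le L^3$, property (i) holds. Suppose that $x$ is regular and $\|A(x'-x)\|_\infty<1$. Then $|a_i^T(x'-x)|<m_i/\Lambda$ for all $i$. So $x'$ follows the same path as $x$ and has the same numbers $r_i$. This proves (ii).

\smallskip
\emph{The entropy at the top scale.} Let $J=\E\sum_ij_i$. We have $\varphi_i(r_i^-)<j_i+1$ and $\varphi_i(r_i^+)\ge j_i$. By Lemma~\ref{lem:F}(c), $\varphi_i(r_i^+)$ can only grow if the earlier rows of $A^-$ are replaced by those of $A^+$. Summing over $i$ gives
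\begin{equation}\label{eq:J}
\E\,\Phi_{A^-}(t)\le J+D,\qquad J\le\E\,\Phi_{A^+}(t).
\end{equation}
A nonnegative integer random variable $j$ satisfies $H(j)\le\frac12\E j+2$, by comparison with the distribution $(1-2^{-1/2})2^{-j/2}$. Therefore
\begin{equation}\label{eq:HG}
H(\Gamma(x))\le3D+J/2 .
\end{equation}

We claim that
\begin{equation}\label{eq:top}
\E\,\Phi_{A^+}(t)\le H(\Gamma(x))+2D+1 .
\end{equation}
Fix $\theta$ and a frame of size $t$. Define $\Gamma'(x)=\bigl(\Gamma(x),\floor{A^+x+\theta}\bigr)$, where $A^+$ is the matrix belonging to $\Gamma(x)$. Given $\Gamma(x)$, each coordinate of $A^+x$ lies in an interval of length 2, so its shifted floor takes at most three values. Hence $H(\Gamma'(x))\le H(\Gamma(x))+2D$.

Given its orbit $\{x^{0,\beta}\}_\beta$, the input $x$ is uniform on the orbit. So
\[
\E_x\log\frac1{\Pr_\beta[\Gamma'(x^{0,\beta})=\Gamma'(x)]}=H(\Gamma'(x)\mid\text{orbit})\le H(\Gamma(x))+2D .
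\]
Form $\rho_0$ with the matrix $A^+$. If the frame is edge-disjoint, \eqref{eq:dither} shows that $\rho_0$ is at least the probability in the denominator. In all cases $0\le\log(1/\rho_0)\le t$. By Lemma~\ref{lem:hidden}, the other frames and the passage to an ideal signed frame each change the expectation by at most $\varepsilon t$. Since $2\varepsilon t\le1$, Lemma~\ref{lem:point} gives \eqref{eq:top}.

Combining \eqref{eq:J}--\eqref{eq:top} yields $J\le J/2+5D+1$. Thus $J\le10D+2$ and $\E\,\Phi_{A^-}(t)\le13D$.

\smallskip
\emph{Choice of $\tau$.} We have $\Lambda^2\le w$, so Lemma~\ref{lem:core}(a) gives $\E\,\Phi_A(w^3)\le26D$. The differences $\Phi_A(2\tau)-\Phi_A(\tau)$ for the $\log w$ values $\tau=w^2,2w^2,\dots,w^3/2$ sum to at most $\Phi_A(w^3)$. One of these values satisfies (iii).
\end{proof}

\subsection{The lower bound for butterflies}

We are ready to prove the main result.

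\begin{theorem}\label{thm:main}
For any charges with odd sum on $\BF_L$, a linear decision tree that is correct with probability at least $2/3$ under $\mu$ has depth $\Omega(L^2)$.
\end{theorem}
\begin{proof}
Let $o$ be the output function and $D$ the depth. We may assume $1\le D\le L^2$. Take $\Gamma$, $A$ and $\tau$ from Lemma~\ref{lem:res}, and put $\kappa=234D/\log w$.

First suppose that the signed frame is ideal and independent of $\Gamma(x)$. Since $\tau\ge w^2\ge wL^2$, Lemmas~\ref{lem:point}, \ref{lem:core}(b) and \ref{lem:res}(iii) give
\[
\E\log(\rho_0/\rho_1)\le\kappa,\qquad \E(\rho_1/\rho_0)\le1 .
\]
The negative part of $\log(\rho_0/\rho_1)$ is at most $\rho_1/\rho_0$, so its positive part has expectation at most $\kappa+1$. By Markov's inequality,
\begin{equation}\label{eq:ratio}
\rho_1/\rho_0\ge2^{-8(\kappa+1)}
\end{equation}
with probability at least $7/8$.

Now sign the frame by $x$, and define $N$ from $\theta$ as in \eqref{eq:dither}. Let $\mathcal G$ be the event that $o(x)=v(x)$, the input $x$ is interior, the frame is edge-disjoint, and \eqref{eq:ratio} holds. By Lemma~\ref{lem:hidden},
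\[
\Pr[\mathcal G]\ge1-\tfrac13-\tfrac1{10}-\tfrac18-2\varepsilon\ge\tfrac13 .
\]

Fix $\theta$ and the frame. The values of $\bigl(\Gamma(x'),\floor{A_{\Gamma(x')}x'+\theta}\bigr)$ partition $\{0,1\}^E$ into cells, and $o$ is constant on each cell. Write $C(x')$ for the cell of $x'$. Let $\lambda_0$ and $\lambda_1$ be the laws of $x^{0,\beta}$ and $x^{\alpha,\beta}$ for a fixed $x$. These laws and the vertex $v(x)$ depend only on the orbit $\{x^{0,\beta}\}_\beta$. We have
\[
\Pr_{\alpha,\beta}\bigl[o(x^{\alpha,\beta})=v(x)\bigr]
\ \ge\sum_{\substack{C:\ \lambda_0(C)>0\\ o=v(x)\text{ on }C}}\lambda_1(C)
\ =\ \E_{x'\sim\lambda_0}\Bigl[\mathbf 1\{o(x')=v(x')\}\,\frac{\lambda_1(C(x'))}{\lambda_0(C(x'))}\Bigr].
\]
Given its orbit, $x$ itself has law $\lambda_0$. So after averaging over $x$ we may replace $x'$ by $x$ on the right.

If $x$ is interior, then $C(x)=\{x':\floor{Ax'+\theta}=\floor{Ax+\theta}\}$. Hence on $\mathcal G$ the ratio $\lambda_1(C(x))/\lambda_0(C(x))$ equals $\rho_1/\rho_0$, by \eqref{eq:dither}. Averaging over $\theta$ and the frame, and using Lemma~\ref{lem:sym}, we get
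\[
\frac3w\ \ge\ \Pr\bigl[o(x^{\alpha,\beta})=v(x)\bigr]\ \ge\ \frac13\,2^{-8(\kappa+1)} .
\]
Therefore $\log w\le8\kappa+12$, that is, $D\ge\log w\,(\log w-12)/1872$. As $\log w=\floor{L/100}$, the theorem follows.
\end{proof}

By Yao's principle, the same bound holds for randomized linear decision trees with error at most $1/3$.

\subsection{Grids are as hard as butterflies}

We next transfer the bound to grids with another integral affine map.

\begin{proposition}\label{prop:grid}
For any charges with odd sum on the $k\times k$ grid, a linear decision tree that is correct on all inputs has depth $\Omega(\log^2k)$.
\end{proposition}
\begin{proof}
Every simple graph with $\nu$ vertices and maximum degree 4 has an orthogonal drawing in a square grid of side $O(\nu)$ \cite{BK}. In such a drawing the vertices are distinct grid points, and the edges are edge-disjoint grid paths between them. Draw $\BF_L$ in our grid, with $L=\Theta(\log k)$.

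Complementing the variables along a path changes the charges at its two ends, and this is an integral affine map. So we may assume that the charges vanish at all grid points that are not vertices of $\BF_L$. For an assignment $x$ on $\BF_L$, let $f(x)$ take the value $x_e$ on the grid path of $e$ and the value 0 on unused grid edges. A path contributes an even amount at each of its inner points. Hence $f(x)$ violates exactly the vertices that $x$ violates. Now apply Proposition~\ref{prop:pull} and Theorem~\ref{thm:main}.
\end{proof}

\begin{corollary}\label{cor:depth}
Let $G$ be a square grid or a wrapped butterfly on $n$ vertices. The minimum depth of a branching tree for $P(G,c)$ is $\Theta(\log^2n)$.
\end{corollary}
\begin{proof}
The upper bound holds for all graphs of bounded degree \cite{BFI}. The lower bound follows from Proposition~\ref{prop:ldt}(a), Theorem~\ref{thm:main} and Proposition~\ref{prop:grid}.
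\end{proof}

\begin{corollary}\label{cor:cp}
For the same graphs, the minimum number of lines in a tree-like semantic refutation of $P(G,c)$ is $n^{\Theta(\log n)}$. In particular, tree-like Gomory--Chv\'atal refutations have $n^{\Omega(\log n)}$ lines.
\end{corollary}
\begin{proof}
The lower bound follows in the same way from Proposition~\ref{prop:ldt}(b).

For the upper bound we use the search of \cite{BFI} with a lexicographic ordering, in the spirit of \cite{DT}. Keep a set $U$ that contains an odd number of violated vertices, starting with $V$. Split it into halves $U'$ and $U''$, and ask for the value of $\sum_{e\in\delta(U')}x_e$. The answer tells which half to keep. When one vertex remains, read the variables at that vertex. This multiway tree has $n^{O(\log n)}$ leaves, and all inputs that reach a given leaf falsify a common clause.

Order the leaves lexicographically by their answers. If a leaf has queries $f_j$ and answers $s_j$, then $x$ reaches this leaf or a later one exactly when
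\[
\sum_j(|E|+1)^{-j}\bigl(f_j(x)-s_j\bigr)\ge0 .
\]
The first of these inequalities holds for all 0-1 vectors. Each of them, together with the clause of its leaf, implies the next one, and the last implies $0\ge1$.
\end{proof}

\section{Branching after binarization}\label{sec:bin}

Dash, G\"unl\"uk and Hildebrand \cite{DGH} give a polytope for which binarization roughly halves the size of a tree that branches on single variables; see \cite{ACD} for later work on binarizations. We next show that the gain in depth can be unbounded, even against general disjunctions.

Let $G$ be as in Corollary~\ref{cor:depth}. Let $\mathcal U$ be the family obtained from $V$ by halving sets until they are singletons. For each $U\in\mathcal U$, add an integer variable $s_U=\sum_{e\in\delta(U)}x_e$ with range $\{0,\dots,|E|\}$. These variables alone do not help. The map $x\mapsto(x,s)$ is integral affine, so by Proposition~\ref{prop:pull} the depth is still $\Omega(\log^2n)$.

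\begin{proposition}\label{prop:bin}
If every $s_U$ is given the logarithmic, the unary or the full binarization, then the resulting formulation has a branching tree with depth $O(\log n)$ and $O(n)$ nodes.
\end{proposition}
\begin{proof}
Consider first the logarithmic binarization $s_U=\sum_{j\ge0}2^jz_{Uj}$, with $0\le z_{Uj}\le1$. Call $U$ \emph{wrong} at a node if $z_{U0}$ is fixed there to a value of different parity from $\sum_{v\in U}c_v$. The set $V$ is wrong at the root, because $s_V=0$.

Suppose that $U$ is wrong and has halves $U'$ and $U''$. Branch on $z_{U'0}$. In the child where $U'$ is not wrong, branch on $z_{U''0}$. Recurse wherever a half is wrong. At the one remaining node, $z_{U'0}+z_{U''0}-z_{U0}$ is fixed to an odd integer. But $s_{U'}+s_{U''}-s_U$ is twice the sum of $x$ over the edges between $U'$ and $U''$. So some integral linear form is fixed to a value in $\Z+\frac12$, and one split closes the node.

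If $U=\{v\}$ is wrong, branch on the at most four edges at $v$. At each resulting node, either a clause fails or $s_U-z_{U0}$ is fixed to an odd integer. In the second case one split on $\sum_{j\ge1}2^{j-1}z_{Uj}$ closes the node. Each set in $\mathcal U$ is treated once, with $O(1)$ nodes, which gives both bounds.

Finally, it is shown in \cite{DGH} that the unary and the full binarization polytope can be mapped into any binarization polytope with the same range by an integral affine map that fixes the binarized variable. Proposition~\ref{prop:pull} therefore transfers the tree to these formulations.
\end{proof}

\end{document}
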